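\documentclass[12pt]{article}
\parskip=\medskipamount
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\hE{\hat{\mathbb E}}
\def\L{\mathcal L}
\def\M{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Stark localization in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf (1).} For $F=(F_1,F_2)\in\R^2$, consider on $\ell^2(\Z^2;\mathbb C^d)$ the Stark operator
\[
H=A_\omega+F\cdot n.\tag{1.0}
\]
Here $\omega$ lies in a standard probability space with an ergodic measure preserving action $T$ of $\Z^2$. The operator $A_\omega$ is self-adjoint and measurable in $\omega$, and for some $C_0,a>0$ its $d\times d$ blocks satisfy
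\[
A_{T^l\omega}(m,n)=A_\omega(m+l,n+l),\qquad \|A_\omega(m,n)\|\le C_0e^{-2a|m-n|}.\tag{1.1}
\]

\begin{theorem}
Let $F_2\ne0$ be arbitrary. For Lebesgue almost every $F_1$ there is $\kappa>0$ such that the following holds almost surely. The operator $H$ has pure point spectrum, every eigenfunction satisfies $e^{\kappa|n|}\psi\in\ell^2$, and
\[
\sup_{t\in\R}\big\|e^{\kappa|n|}e^{-itH}1_{[-E_0,E_0]}(H)\varphi\big\|<\infty\tag{1.2}
\]
for all $E_0>0$ and all finitely supported $\varphi$.
\end{theorem}

The field need not be strong and the medium need not be random. Periodic operators with any number of bands, the Hofstadter operator at any flux, and the Laplacian with any bounded ergodic potential are all covered. For the Hofstadter operator, localization in irrational field directions was predicted on numerical and heuristic grounds (see \cite{KCM}). Some fields must be excluded, as the Laplacian with $F_1=0$ shows.

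If $A$ is translation invariant, then (1.0) is the quasi-energy operator of a $d$-level system driven with the two frequencies $F_1,F_2$. We deduce in (8) a Floquet theorem without smallness condition: {\it every analytic two-frequency linear system with unitary evolution is analytically reducible for almost every frequency vector.}

To our knowledge, both problems were open outside the perturbative regime. KAM arguments give point spectrum or reducibility near constant systems \cite{BJL,K1}. Far from constants, renormalization gives density of reducible systems \cite{K2,Ka} and a classification for $SO(3)$ \cite{HPZ}, but does not decide whether a given system is reducible. Non-reducible systems with Diophantine frequencies exist \cite{BJL,E,Ry}. Results at all couplings are known for related one-dimensional models with explicit Lyapunov exponents, such as electric quantum walks \cite{CW} and the tangent model of \cite{SW}.

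We follow the scheme of Bourgain's note \cite{B}. A soft argument of Kotani type gives a positive exponent for a stationary system. This yields good boxes with positive density along an individual orbit, and a perturbation of the energy turns them into decay on long intervals.

Kotani's theorem does not apply to (1.0). Its role is taken by Lemmas 3 and 4, where the direction of the field is made complex, in the spirit of Herman's subharmonicity argument \cite{H}. The energy perturbation in \cite{B} discards a set of energies of small measure. Lemmas 6 and 7 discard only the energies very close to finite volume eigenvalues, which allows us to reach localization.

\bigskip
\noindent{\bf (2).} Write $n=(j,k)$ and let $X,Y$ be multiplication by $j,k$. After dividing by $F_2$ we may assume
\[
H=A+D,\qquad D=\alpha X+Y,\qquad |\alpha|\le\alpha_0,
\]
with $\alpha_0$ a fixed positive integer. Constants $C$ depend only on $C_0,a,d,\alpha_0$. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Functions of $n$ act by multiplication.

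For an interval $\Lambda\subset\Z$, finite or not, let $P_\Lambda$ be the projection on the slab $\Lambda\times\Z$ and $H_\Lambda$ the restriction of $H$ to it. Put $G_\Lambda(z)=(H_\Lambda-z)^{-1}P_\Lambda$, $G=G_\Z$ and $P_j=P_{\{j\}}$. From $G_\Lambda=(D-z)^{-1}P_\Lambda(1-AG_\Lambda)$ we get, for real $q$,
\[
\|qG_\Lambda(E+i)\|_2^2\le C\sum_{j\in\Lambda,\,k\in\Z}\frac{q(j,k)^2}{1+(\alpha j+k-E)^2}.\tag{2.1}
\]
If $q$ depends only on $j$, it follows that
\[
\|qG_\Lambda(E+i\eta)\|_2^2\le C\eta^{-2}\sum_{j\in\Lambda}q(j)^2\qquad(0<|\eta|\le1).\tag{2.2}
\]
In particular, for finite $\Lambda$ the spectrum of $H_\Lambda$ is discrete, with at most $C|\Lambda|$ eigenvalues in any unit interval.

The first lemma is a standard fractional moment bound (cf.\ \cite{A}).

\begin{lemma}
For real $q_1,q_2\in\ell^2(\Z)$, viewed as functions of $j$, and $0<|\eta|\le1$,
\[
\int_s^{s+1}\|q_1G_\Lambda(E+i\eta)q_2\|^{1/2}dE\le C\big(\|q_1\|_{\ell^2}\|q_2\|_{\ell^2}\big)^{1/2}.
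\]
\end{lemma}

\begin{proof}
Kolmogorov's inequality for Cauchy transforms gives
\[
\int_s^{s+1}|\langle f,G_\Lambda f'\rangle|^{1/2}dE\le C(\|f\|\|f'\|)^{1/2}.
\]
Take $f=B_1^*\xi$, $f'=B_2\xi'$, with $B_1,B_2$ Hilbert--Schmidt and $\xi,\xi'$ independent standard Gaussian sequences. Averaging and using Khintchine's inequality gives
\[
\int_s^{s+1}\|B_1G_\Lambda B_2\|_2^{1/2}dE\le C(\|B_1\|_2\|B_2\|_2)^{1/2}.
\]
Now use (2.2) and, with $\zeta=s+i$, the identity
\[
G_\Lambda(z)=G_\Lambda(\zeta)+(z-\zeta)G_\Lambda(\zeta)^2+(z-\zeta)^2G_\Lambda(\zeta)G_\Lambda(z)G_\Lambda(\zeta).\qedhere
\]
\end{proof}

Translation by $l$ turns $H_\omega-E$ into $H_{T^l\omega}-(E-\alpha l_1-l_2)$. So the norms and traces attached to slabs are functions on the space of pairs $(\omega,E)$ modulo $(\omega,E)\sim(T^{(0,1)}\omega,E-1)$. We give this space the probability measure $\hE=\E\int_0^1dE$. It is preserved by translations in $E$ and by
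\[
S(\omega,E)=(T^{(1,0)}\omega,E-\alpha),
\]
which moves slabs by one step.

\begin{proposition}[\cite{PS}]
For an ergodic measure preserving action of $\R^2$ on a standard probability space, the non-ergodic elements lie in a countable union of affine lines.
\end{proposition}

Apply this to the suspension of $T$. For a.e.\ $\alpha$ the flow in the direction $(1,-\alpha)$ is ergodic. Its return map is $S$, so {\it $S$ is ergodic for a.e.\ $\alpha$.}

For half-integers $c,c'$, set
\[
p_c(j)=e^{-a|j-c|},\qquad g_\Lambda(c',c)=\|p_{c'}G_\Lambda(z)p_c\|.
\]
For $I=(c,c')\cap\Z$, define the transmission through the slab by
\[
\tau(I)=\tau(I;z)=e^{-a|I|}+g_I(c',c)+g_I(c,c').
\]
We write $U\preceq U'$ if $U\le\Theta U'$, where $\Theta\ge1$ is a constant times a product of a bounded number of factors of the form $1+g_\Lambda(c,c)$. For $z=E+i\eta$ and $0<|\eta|\le1$, Lemma 1 and the bound $\|G_\Lambda\|\le1/|\eta|$ give
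\[
\hE\log\Theta\le C,\qquad \log\Theta\le C\log(2/|\eta|).\tag{2.3}
\]

\begin{lemma}
Let $I=(c,c')\cap\Z$ and $I'=(c',c'')\cap\Z$. For every interval $\Lambda\supset I$,
\[
\tau(I)\preceq e^{-a|I|}+g_\Lambda(c',c)+g_\Lambda(c,c')\preceq\tau(I).\tag{2.4}
\]
Moreover
\[
\tau(I\cup I')\preceq\tau(I)\tau(I').\tag{2.5}
\]
\end{lemma}

\begin{proof}
Cut $\Lambda$ at $c$ into a left part $\Lambda'$ and a right part $\Lambda''$. Put $G_0=G_{\Lambda'}+G_{\Lambda''}$ and $g_0=\max(g_{\Lambda'},g_{\Lambda''})$. By (1.1) and Schur's test, the part of $A$ crossing the cut is $p_c\Gamma p_c$ with $\|\Gamma\|\le C$. Therefore
\[
G_0-G_\Lambda=G_\Lambda p_c\Gamma p_cG_0=G_0p_c\Gamma p_cG_\Lambda.\tag{2.6}
\]
This gives $g_\Lambda(c',c)\preceq g_0(c',c)\preceq g_\Lambda(c',c)$. On $\Lambda'$ we have $p_{c'}=e^{-a|I|}p_c$, so $g_{\Lambda'}(c',c)\preceq e^{-a|I|}$. Thus replacing $\Lambda$ by $\Lambda''$ changes $e^{-a|I|}+g_\Lambda(c',c)$ only by a factor $\Theta^{\pm1}$. Cutting next at $c'$, and arguing in the same way for $g_\Lambda(c,c')$, proves (2.4).

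For (2.5), cut $\Lambda=I\cup I'$ at $c'$. By (2.6),
\[
g_\Lambda(c'',c)\le g_0(c'',c)+Cg_\Lambda(c'',c')g_0(c',c).
\]
The first term is at most $e^{-a|I'|}g_I(c',c)+e^{-a|I|}g_{I'}(c'',c')\le2\tau(I)\tau(I')$. In the second, $g_\Lambda(c'',c')\preceq\tau(I')$ by (2.4), and
\[
g_0(c',c)\le g_I(c',c)+e^{-a|I|}g_{I'}(c',c')\preceq\tau(I).
\]
The term $g_\Lambda(c,c'')$ is symmetric.
\end{proof}

\bigskip
\noindent{\bf (3).} Let $P=P_{[1,\infty)}$, $P^\perp=1-P$, $\Sigma=P-P^\perp$ and $p=p_{1/2}$. We consider
\[
\L=H-E+i\eta\Sigma,
\]
which absorbs on one half-plane and amplifies on the other. A wave crossing the plane without reflection would be an approximate null vector of $\L$ or $\L^*$. The next lemma will rule this out.

\begin{lemma}
For every $\omega$ and $0<\eta\le1$,
\[
\int_{-\alpha_0}^{\alpha_0}\int_0^1\log^+\big(\eta\|\L^{-1}\|\big)\,dE\,d\alpha\le C.
\]
\end{lemma}

We use the following facts about determinants.

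\begin{proposition}[\cite{GK}, Chapters II, IV, V]
If $W$ is trace class, then $|\det(1-W)|\le\det(1+|W|)$ and
\[
\|(1-W)^{-1}\|\le\frac{\det(1+|W|)}{|\det(1-W)|}.
\]
If $B$ is Hilbert--Schmidt, then $\det(1+|B^2|)\le\det(1+B^*B)$.
\end{proposition}

\begin{proof}[Proof of Lemma 3]
Substitute $E=E'+\alpha/2$. It suffices to bound the integral in $\alpha$ uniformly in $E'\in\R$. Write
\[
\L=D'+A_0+p\Gamma p,\qquad D'=\alpha(X-\tfrac12)+Y-E'+i\eta\Sigma,
\]
where $A_0=PAP+P^\perp AP^\perp$ and $\|\Gamma\|\le C$. Let $\alpha$ range over the closed upper half-plane. The imaginary part of $\Sigma(D'+A_0)$ is
\[
b=\eta+(\im\alpha)|X-\tfrac12|\ge\eta.
\]
Hence $K=(D'+A_0)^{-1}$ exists, commutes with $\Sigma$, and satisfies $\|K\|\le1/\eta$ and $\re(i\Sigma K)=K^*bK$.

The diagonal operator $D'^{-1}$ is holomorphic for $\im\alpha>0$ and strongly continuous up to the real axis. Also $D'^{-1}p$ is bounded and continuous in Hilbert--Schmidt norm, with a bound depending on $\eta$. These properties pass to $K=(1-KA_0)D'^{-1}$ and to $Kp$. Put
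\[
Z=pKp,\qquad V=i\Sigma Z,\qquad W=(Z\Gamma)^2.
\]
Then $\re V=pK^*bKp\ge0$. The function $\det(1-W)$ is bounded and continuous on the closed half-plane and holomorphic inside.

At $\alpha=it$ with $t\ge2$ we have $b\ge t/2$. Summing over $k$ first,
\[
\|D'^{-1}p\|_2^2\le C/t,\qquad \|b^{1/2}D'^{-1}p\|_2\le C,\qquad \|b^{1/2}D'^{-1}\|\le1.
\]
By the resolvent identity, $\|Kp\|_2^2\le C/t$ and $\|b^{1/2}Kp\|_2\le C$. So we can fix $t$, independently of $\omega,E',\eta$, such that
\[
\|W(it)\|_1\le\tfrac12,\qquad \tr\re V(it)+\|V(it)\|_2^2\le C.\tag{3.1}
\]

Let $m$ be harmonic measure on $\R$ at $it$. We claim that
\begin{gather*}
\int\eta\|Kp\|_2^2\,dm\le C,\tag{3.2}\\
\int\log\det(1+Z^*Z)\,dm\le C,\tag{3.3}\\
\int\log|\det(1-W)|\,dm\ge-\log2.\tag{3.4}
\end{gather*}
On the real axis the integrand of (3.2) is $\tr\re V$. The diagonal entries of $\re V$ are nonnegative bounded harmonic functions, so (3.1) gives (3.2).

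For (3.3), let $V_r$ be the compression of $V$ to $[-r,r]^2$. As $\re V_r\ge0$, the function
\[
2\log|\det(1+V_r)|=\log\det(1+2\re V_r+V_r^*V_r)
\]
is bounded and harmonic, and it dominates $\log\det(1+V_r^*V_r)$. Its value at $it$ is at most $C$ by (3.1). Let $r\to\infty$, and use Fatou's lemma and $V^*V=Z^*Z$.

Finally, (3.4) is Jensen's inequality, since $|\det(1-W(it))|\ge\frac12$.

Proposition 2 gives $\log\det(1+|W|)\le C\log\det(1+Z^*Z)$. Together with (3.3) and (3.4), it then gives
\[
\int\log^+\|(1-W)^{-1}\|\,dm\le C.\tag{3.5}
\]
For real $\alpha$ the operator $K$ is normal, so $\|pK\|_2=\|Kp\|_2$. The identity
\[
\L^{-1}=K-Kp\,\Gamma(1-Z\Gamma)(1-W)^{-1}pK
\]
therefore implies
\[
\eta\|\L^{-1}\|\le1+C\eta\|Kp\|_2^2\,(1+\|Z\|)\,\|(1-W)^{-1}\|.
\]
Take logarithms and use (3.2), (3.3) and (3.5). Since $d\alpha\le C\,dm$ on $[-\alpha_0,\alpha_0]$, the lemma follows.
\end{proof}

\bigskip
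\noindent{\bf (4).} We now exclude ballistic motion. The asymptotic velocity used below is familiar from the periodic case \cite{AK}. It is the same in the past and in the future, and this replaces the reflectionless property of Kotani theory. Let $\chi_r$ be the projection on $[-r,r]^2$.

\begin{lemma}
For a.e.\ $\alpha$, we have $\E\|Xe^{-itH}\chi_0\|_2^2=o(t^2)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By Lemma 3 and Fatou's lemma, for a.e.\ $\alpha$ there is a sequence $\eta\to0$ along which
\[
\eta\|\L^{-1}\|\ \text{ is bounded in probability with respect to }\hE.\tag{4.1}
\]
Fix such an $\alpha$ and this sequence.

Call a uniformly bounded family $B_\omega$ covariant if it obeys the first relation in (1.1), and put $\langle B\rangle=\E\tr B(0,0)$. The family $e^{-isH}$ is covariant up to scalar phases. By stationarity, $B\mapsto e^{isH}Be^{-isH}$ is thus a strongly continuous unitary group for the norm $\langle B^*B\rangle^{1/2}$ on covariant families.

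The current $J=i[A,X]$ is covariant, and $\langle J\rangle=0$. Differentiating with bounded truncations of $X$ in place of $X$, and passing to the limit, gives
\[
e^{itH}Xe^{-itH}=X+tQ_t,\qquad Q_t=\frac1t\int_0^te^{isH}Je^{-isH}ds.\tag{4.2}
\]
By von Neumann's ergodic theorem, $Q_t$ converges in this norm to one and the same limit $Q$ as $t\to\pm\infty$. The limit is covariant and self-adjoint, commutes with $H$, and has $\langle Q\rangle=0$. The lemma says that $Q=0$.

Suppose $Q\ne0$. Then $\Pi=1_{(0,\infty)}(Q)$ is covariant, commutes with $H$, and
\[
\langle J\Pi\rangle=\langle Q\Pi\rangle>0.\tag{4.3}
\]

Every sequence $|t|\to\infty$ has a subsequence along which $Q_t\to Q$ strongly, almost surely. Along it, $e^{itH}(X/t)e^{-itH}=Q_t+X/t$ converges to $Q$ on finitely supported vectors. These form a common core, so the convergence holds in the strong resolvent sense. Apply a continuous function with values in $[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[\varepsilon,\infty)$, and let $\varepsilon\to0$. We obtain, for each fixed vector $\varphi$,
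\[
\E\|P^\perp e^{-itH}\Pi\varphi\|^2+\E\|Pe^{itH}\Pi\varphi\|^2\to0\qquad(t\to+\infty).\tag{4.4}
\]

Put $\Phi=\eta^{3/2}((H-E)^2+\eta^2)^{-1}$. Then
\[
\L^*\Phi=\eta^{3/2}\big(PG(E-i\eta)+P^\perp G(E+i\eta)\big).
\]
By Plancherel's theorem, $\E\int_\R\|\L^*\Phi\Pi\varphi\|^2dE$ is $2\pi\eta^3$ times the integral of the left side of (4.4) against $e^{-2\eta t}dt$ over $t>0$. It is therefore $o(\eta^2)$. With (4.1), this gives
\[
\|\Phi\Pi\varphi\|\le\eta\|\L^{-1}\|\cdot\eta^{-1}\|\L^*\Phi\Pi\varphi\|\to0\quad\text{in probability}.\tag{4.5}
\]

We contradict (4.3) by computing the flux through the cut. Let $\Delta=i[A,P]=i[H,P]$. This is $p\Gamma'p$ with $\|\Gamma'\|\le C$, so $\Phi\Delta\Phi$ is trace class by (2.2). Put
\[
\mathcal I=\tr(\Phi\Delta\Phi\Pi),\qquad f(H)=\int_0^1\Phi^2dE.
\]
Uniformly in $\eta\le1$ we have $0\le f(x)\le C(1+x^2)^{-1}$, and $\sum_{k\in\Z}f(x+k)=\pi/2$. Now
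\[
\hE\mathcal I=\sum_{m,n}\E\tr\big[\Delta(m,n)\,(\Pi f(H))(n,m)\big],
\]
and the sum converges absolutely by (1.1) and (2.1). Translate $m$ to the origin, first in $k$ and then in $j$. The sum over $k$ replaces $f$ by $\pi/2$. The horizontal translates of $\Delta$ add up to $J$. Hence
\[
\hE\mathcal I=\tfrac\pi2\langle J\Pi\rangle.\tag{4.6}
\]

Let $\mathcal R_r=\|\Phi(\Delta-\chi_r\Delta\chi_r)\Phi\|_1$. Then $\mathcal R_r\le C\|p\Phi\|_2\|(1-\chi_r)p\Phi\|_2$. By (2.1) and the bound on $f$, $\hE\mathcal R_r\to0$ as $r\to\infty$, uniformly in $\eta$. For fixed $r$, (4.5) shows that $\tr(\Phi\chi_r\Delta\chi_r\Phi\Pi)\to0$ in probability. Hence $\mathcal I\to0$ in probability.

On the other hand,
\[
\|\Phi\Delta\Phi\|\le2\|\Phi\|\,\|(H-E)\Phi\|\le1.
\]
So the first $\operatorname{rank}\chi_r$ singular values of $\Phi\Delta\Phi$ are at most $1$, and the others add up to at most $\mathcal R_r$. Thus $|\mathcal I|\le\operatorname{rank}\chi_r+\mathcal R_r$ for every $r$, and $\mathcal I$ is uniformly integrable. It follows that $\hE\mathcal I\to0$, against (4.3) and (4.6).
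\end{proof}

\bigskip
\noindent{\bf (5).} Subadditivity upgrades Lemma 4 to a positive exponent.

\begin{lemma}
For a.e.\ $\alpha$ there are an integer $\ell_1\ge1$ and $\eta_1\in(0,1]$ such that, with $\gamma=1/\ell_1$,
\[
\hE\log\tau([1,\ell];E+i\eta)\le-\gamma\ell
\]
for all $0<|\eta|\le\eta_1$ and all positive multiples $\ell$ of $\ell_1$.
\end{lemma}

\begin{proof}
Denote the left side by $\phi_\eta(\ell)$. By (2.3) and (2.5),
\[
\phi_\eta(\ell+\ell')\le\phi_\eta(\ell)+\phi_\eta(\ell')+C_1
\]
with $C_1\ge0$ independent of $\eta$. It suffices to find $\ell_1,\eta_1$ with $\phi_\eta(\ell_1)\le-C_1-1$ for $0<|\eta|\le\eta_1$.

Let $\eta\downarrow0$. Stationarity in $k$ and Plancherel's theorem give
\[
\beta(j)^2:=\hE\|P_jG(E+i\eta)P_0\|_2^2=2\pi\int_0^\infty e^{-2\eta t}\,\E\|P_je^{-itH}\chi_0\|_2^2\,dt.
\]
So $\beta(j)^2\le C/\eta$, and $\sum_jj^2\beta(j)^2=o(\eta^{-3})$ by Lemma 4. Choose integers $N=N(\eta)\ge\eta^{-1/2}$ with $\eta N\to0$ so slowly that the last sum is $o(N^3)$. Then
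\[
\beta(j)\le CN,\qquad \sum_{|j|\ge N/2}\beta(j)^2=o(N).
\]
By stationarity in $j$,
\[
\hE\big[g_\Z(c+\ell,c)+g_\Z(c,c+\ell)\big]\le C\sum_je^{-a||j|-\ell|/2}\beta(j).
\]
By Cauchy--Schwarz, the average of the right side over $N\le\ell<2N$ tends to $0$. Choose $\ell=\ell(\eta)$ in this range at which it is smallest, and put $I=[1,\ell]$. By (2.3) and (2.4), $\tau(I;E+i\eta)\to0$ in probability.

Now let $0<|\eta'|\le\eta$, $z=E+i\eta$ and $z'=E+i\eta'$. For endpoints $c,c'$ of $I$, in either order,
\[
\|p_{c'}(G_I(z')-G_I(z))p_c\|\le2\eta\,\|p_{c'}G_I(z')P_I\|\,\|P_IG_I(z)p_c\|.
\]
Lemma 1 and Cauchy--Schwarz give $\hE|\tau(I;z')-\tau(I;z)|^{1/4}\le C(\eta\ell)^{1/4}\to0$. So $\tau(I;z')\to0$ in probability, uniformly in $\eta'$. As $\hE\tau^{1/2}\le C$ by Lemma 1, we conclude that $\phi_{\eta'}(\ell)\to-\infty$ uniformly in $\eta'$. Take for $\eta_1$ a small enough $\eta$, and $\ell_1=\ell(\eta_1)$.
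\end{proof}

\bigskip
\noindent{\bf (6).} We now pass from averages to an individual $\omega$ and to all energies. Lemma 5 will be used on a small circle around a real energy. The cost of moving to the centre depends on how the eigenvalues cluster. (Equidistribution of finite volume spectra plays a similar role in \cite{SW}.)

\begin{lemma}
For a.e.\ $(\alpha,\omega)$ and every $E_0$ there is $C_*$ with the following property. If $N\ge1$, $\Lambda\subset[-N,N]$, $|E|\le E_0$ and $\delta\in\{1,\frac12,\frac14,\dots\}$, then $H_\Lambda$ has at most
\[
C_*(\delta^{1/4}N+\delta^{-5})
\]
eigenvalues in $[E-\delta,E+\delta]$.
\end{lemma}

\begin{proof}
For a finite interval $I$, with $E_i$ the eigenvalues of $H_I$, put
\[
\nu_I(E)=\delta^2\|G_I(E+i\delta)\|_2^2=\sum_i\frac{\delta^2}{(E_i-E)^2+\delta^2}.
\]
The number to be estimated is at most $2\nu_\Lambda(E)$. We use three properties of $\nu$.

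(i) $\nu_I\le C|I|$ and $\int_s^{s+1}\nu_I\,dE\le C\delta|I|$. This follows from the eigenvalue count after (2.2).

(ii) A self-adjoint perturbation of $H_I-E$ of norm at most $\delta$ changes $\nu_I$ by a factor at most $4$. This follows from the resolvent identity.

(iii) If $\Lambda$ is partitioned into $r$ intervals $I$, then $\nu_\Lambda\le2\sum\nu_I+Cr\delta^{-2}$. Indeed, the part of $A$ joining different intervals is $\Gamma q$, where $\|\Gamma\|\le C$ and $q$ is the maximum of $p_c$ over the cuts. With $G_0=\sum G_I$, (2.2) gives
\[
\delta^2\|G_\Lambda-G_0\|_2^2\le C\|qG_0\|_2^2\le Cr\delta^{-2}.
\]

Let $\ell=\delta^{-3}$, $I_u=u\ell+[1,\ell]$, and
\[
h_\delta=\delta^5\sum_{0\le u<\delta^{-2}}\nu_{I_u}.
\]
We claim that
\[
\int_{-\alpha_0}^{\alpha_0}\hE h_\delta^2\,d\alpha\le C\delta^2.\tag{6.1}
\]
By stationarity we need only consider the products $\nu_{I_0}\nu_{I_u}$. For $u<1/\delta$, their integral is at most $C\ell^2\delta$ by (i).

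For $u\ge1/\delta$, divide the range of $\alpha$ into intervals of length $\delta/\ell$. On the interval starting at $\alpha'$, (ii) gives
\[
\nu_{I_0}(\alpha,E)\le4\nu_{I_0}(\alpha',E),\qquad
\nu_{I_u}(\alpha,E)\le4\nu_{I_u}\big(\alpha',E-(\alpha-\alpha')u\ell\big).
\]
The last energy sweeps an interval of length $u\delta\ge1$. Applying (i) first in $\alpha$ and then in $E$, the integral of the product is at most $C\ell^2\delta^2$. Summing over all pairs gives (6.1).

Let $f_\delta(\omega,E)=\sup_{|E'-E|\le1}h_\delta(\omega,E')$. By (ii), $f_\delta^2\le C\delta^{-1}\int_{E-2}^{E+2}h_\delta^2$. Hence $\int\hE f_\delta\,d\alpha\le C\delta^{1/2}$, and $f=\sum_\delta\delta^{-1/4}f_\delta$ satisfies $\hE f<\infty$ for a.e.\ $\alpha$. By Birkhoff's theorem, for a.e.\ $(\omega,E)$ there is $C_*$ such that
\[
\sum_{|j|\le N+1}f_\delta(S^j(\omega,E))\le C_*\delta^{1/4}N\qquad\text{for all }N,\delta.\tag{6.2}
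\]

Fix a residue class modulo $\delta^{-5}$. Partition $\Lambda$ into the intervals $j+[1,\delta^{-5}]\subset\Lambda$ with $j$ in this class, and at most two shorter intervals. Subdivide the former into intervals of length $\ell$. Apply (iii), use (i) for the two remainders, and average over the residue class. For $|E'-E|\le1$ this gives
\[
\nu_\Lambda(E')\le2\sum_{|j|\le N+1}f_\delta(S^j(\omega,E))+C\delta^{-5}+C\delta N.
\]
Finitely many energies $E$ satisfying (6.2) suffice to cover $[-E_0,E_0]$.
\end{proof}

\begin{lemma}
Let $\gamma=\gamma(\alpha)$ be as in Lemma 5. For a.e.\ $(\alpha,\omega)$, every $E_0$ and all large $N$, the following holds. Let $\Lambda=(c,c'')\cap\Z\subset[-N,N]$, and let $c'$ be a half-integer with $c'-c\ge N/10$ and $c''-c'\ge N/10$. If
\[
|E|\le E_0,\qquad \dist(E,\sigma(H_\Lambda))\ge N^{-9},\tag{6.3}
\]
then at $z=E$
\[
g_\Lambda(c',c)+g_\Lambda(c',c'')\le e^{-\gamma N/40}.
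\]
\end{lemma}

\begin{proof}
Take $\alpha$ such that $S$ is ergodic and Lemma 5 holds. Let $\rho\le\eta_1$ be dyadic, and let $\M$ denote the mean over the circle $|z-E|=\rho$. By (2.3), $\M\log\Theta\le C_\rho:=C\log(2/\rho)$. Choose a multiple $\ell$ of $\ell_1$ with $\gamma\ell\ge2C_\rho$, and set
\[
v(\omega,E)=\M\log\tau([1,\ell]).
\]
By Lemma 5, $\hE v\le-\gamma\ell$. On the circle, $e^{-a\ell}\le\tau\le3/|\im z|$, and $\tau$ is Lipschitz in $E$ with constant $2|\im z|^{-2}$. So $v$ is bounded and uniformly continuous in $E$, uniformly in $\omega$. For a.e.\ $\omega$, Birkhoff's theorem therefore holds locally uniformly in $E$. Thus
\[
\sum_{j\in I}v(S^j(\omega,E))=|I|\,\hE v+o(N),
\]
uniformly for intervals $I\subset[-N,N]$ and $|E|\le E_0$.

Partition $I$ into intervals of length $\ell$ and at most two shorter ones. Apply (2.5) repeatedly and average over the $\ell$ possible offsets. We get
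\[
\M\log\tau(I)\le-\gamma|I|+C_\rho|I|/\ell+o(N)\le-\tfrac12\gamma|I|+o(N).
\]
By (2.4), each of the two functions $g=g_\Lambda(c',c)$ and $g=g_\Lambda(c',c'')$ satisfies
\[
\M\log g\le-\gamma N/20+o(N).\tag{6.4}
\]
For a.e.\ $\omega$ this holds for all dyadic $\rho\le\eta_1$ at once.

Let $E_i$ be the eigenvalues of $H_\Lambda$. After multiplication by $\prod_{|E_i-E|\le\rho}(z-E_i)$, the resolvent is holomorphic near the closed disc. The logarithm of the norm of a holomorphic operator function is subharmonic, so
\[
\log g(E)\le\M\log g+\sum_i\log^+\frac{\rho}{|E-E_i|}.\tag{6.5}
\]
By (6.3), the last sum is at most
\[
\sum_{\substack{N^{-9}\le\delta\le\rho\\ \delta\text{ dyadic}}}\#\{i:|E-E_i|\le\delta\}.
\]
By Lemma 6, the terms with $\delta\ge N^{-1/6}$ contribute at most $CC_*(\rho^{1/4}N+N^{5/6})$. There are $O(\log N)$ other terms. By monotonicity in $\delta$, each is at most $CC_*N^{23/24}$.

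Since $C_*$ does not depend on $\rho$, we may choose $\rho$ so that the sum in (6.5) is at most $\gamma N/100+o(N)$. With (6.4), this proves the lemma.
\end{proof}

\bigskip
\noindent{\bf (7).} We finish the proof of Theorem 1 by the usual elimination of double resonances (cf.\ \cite{DK}). Here the parameter is $\alpha$.

For large $|j|$, put
\[
N=2|j|,\qquad \Lambda_0=[-|j|/3,|j|/3]\cap\Z,\qquad \Lambda_j=j+\Lambda_0.
\]
For a finite interval $\Lambda$, the eigenvalues of $H_\Lambda$ can be labelled as analytic functions of $\alpha$, with derivatives in $[\min\Lambda,\max\Lambda]$. Hence the difference of a branch for $\Lambda_0$ and a branch for $\Lambda_j$ is monotone, with slope at least $1$ in absolute value. It lies in $[-2N^{-9},2N^{-9}]$ only on a set of $\alpha$ of measure at most $4N^{-9}$.

A branch meeting $[-N,N]$ for some $|\alpha|\le\alpha_0$ lies in $[-CN,CN]$ at $\alpha=0$. There are thus at most $CN^2$ such branches for each of the two slabs. The total measure to be excluded is at most $CN^{-5}$, which is summable in $j$. By Borel--Cantelli, for a.e.\ $(\alpha,\omega)$, every $E_0$ and all large $|j|$,
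\[
\text{each $E\in[-E_0,E_0]$ satisfies (6.3) for $\Lambda_0$ or for $\Lambda_j$.}\tag{7.1}
\]
Fix $(\alpha,\omega)$ for which (7.1) and Lemma 7 hold.

Let $w=(1+X^2)^{-1/2}$. Suppose $H\psi=E\psi$ pointwise, with $w\psi\in\ell^2$ and $|E|\le E_0$. If $\Lambda=(c,c'')\cap\Z\subset[-N,N]$ and $E\notin\sigma(H_\Lambda)$, then $P_\Lambda\psi=-G_\Lambda A(1-P_\Lambda)\psi$. So for $j'\in\Lambda$ and $c'=j'+\frac12$,
\[
\|P_{j'}\psi\|\le CN\big(g_\Lambda(c',c)+g_\Lambda(c',c'')\big)\|w\psi\|.
\]
By (7.1) and Lemma 7, for each $j_0$ and all large $|j|$,
\[
\min\big(\|P_{j_0}\psi\|,\|P_j\psi\|\big)\le e^{-\gamma|j|/25}\|w\psi\|.\tag{7.2}
\]
The threshold for $|j|$ depends on $j_0$ and $E_0$, but not on $E$ or $\psi$. If $\psi\ne0$, choose $j_0$ with $P_{j_0}\psi\ne0$. Then (7.2) gives $\|P_j\psi\|\le e^{-\gamma|j|/25}\|w\psi\|$ for large $|j|$. In particular $\psi\in\ell^2$.

By (2.2), $\mu(B)=\|1_B(H)w\|_2^2$ is a locally finite measure, with the same null sets as the spectral resolution of $H$. Let $\varrho_E(m,n)$ be the density of $1_B(H)(m,n)$ with respect to $\mu$. For $\mu$-a.e.\ $E$, the matrix $w\varrho_Ew$ is nonnegative with trace one, and the columns of $\varrho_E$ solve $H\psi=E\psi$. So some column is a nonzero solution with $w\psi\in\ell^2$. By the preceding paragraph, $\mu$-a.e.\ $E$ is an eigenvalue. The spectrum is therefore pure point.

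Let $\Pi_0=1_{[-E_0,E_0]}(H)$, and let $\psi_i$ be an orthonormal basis of its range consisting of eigenfunctions. Since $\sum_i\|w\psi_i\|^2<\infty$, (7.2) gives
\[
\sup_t\|P_je^{-itH}\Pi_0P_{j_0}\|\le\sum_i\|P_j\psi_i\|\,\|P_{j_0}\psi_i\|=O\big(|j|e^{-\gamma|j|/25}\big).\tag{7.3}
\]

It remains to obtain decay along the field. Let $\varepsilon=a/(1+\alpha_0)$ and $u=\min(\varepsilon|D|,r)$. By (1.1), $\|e^uAe^{-u}\|\le C$. From $D\Pi_0=\Pi_0H\Pi_0-A\Pi_0$ we get
\[
\|De^u\Pi_0\|\le C_2\|e^u\Pi_0\|,\qquad C_2=E_0+C.
\]
Splitting according to whether $|D|\le2C_2$ gives $\|e^u\Pi_0\|\le2e^{2\varepsilon C_2}$. Letting $r\to\infty$, we find that $e^{\varepsilon|D|}\Pi_0$ is bounded.

Since $|n|\le(1+\alpha_0)|j|+|D|$, Cauchy--Schwarz combines this bound with (7.2) and (7.3). This gives the exponential decay of the eigenfunctions and (1.2), with $\kappa$ depending only on $\gamma,a,\alpha_0$. As $\alpha_0$ was arbitrary, Theorem 1 is proved.\qed

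\bigskip
\noindent{\bf (8).} When the probability space is a point, Theorem 1 has the following consequence. Put $\mathbb T=\R/2\pi\Z$.

\begin{theorem}
Let $\mathcal H$ be a real analytic function on $\mathbb T^2$ with values in the Hermitian $d\times d$ matrices. For every $F_2\ne0$ and almost every $F_1$, there are a real analytic map $B:\mathbb T^2\to U(d)$ and a constant real diagonal matrix $\mathcal E$ such that the solutions of
\[
i\dot u=\mathcal H(\theta+tF)u\tag{8.1}
\]
are given by
\[
u(t)=B(\theta+tF)\,e^{-it\mathcal E}B(\theta)^{-1}u(0).
\]
In particular all solutions are quasi-periodic.
\end{theorem}

\begin{proof}
The passage from point spectrum to reducibility is standard (cf.\ \cite{BJL}). In the Fourier basis, the operator $-iF\cdot\partial_\theta+\mathcal H(\theta)$ on $L^2(\mathbb T^2;\mathbb C^d)$ has the form (1.0), with $A(m,n)=\hat{\mathcal H}(m-n)$. Take $F$ as in Theorem 1 with rationally independent components. The operator then has a complete set of eigenfunctions, all of them real analytic.

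Multiplication by $e^{in\cdot\theta}$ shifts eigenvalues by $F\cdot n$. Choose one eigenvalue in each class modulo $F\cdot\Z^2$, and an orthonormal basis of each chosen eigenspace for normalized Haar measure. Call the resulting functions $v_r$ and their eigenvalues $E_r$. The eigenvalue equation gives
\[
F\cdot\partial_\theta\langle v_r(\theta),v_s(\theta)\rangle=i(E_s-E_r)\langle v_r(\theta),v_s(\theta)\rangle.
\]
By Fourier expansion, this scalar product vanishes if $E_r\ne E_s$ and is constant otherwise. Hence the vectors $v_r(\theta)$ are orthonormal for every $\theta$, and there are at most $d$ of them. The functions $e^{in\cdot\theta}v_r$ span $L^2$, so there are exactly $d$.

Each $e^{-itE_r}v_r(\theta+tF)$ solves (8.1). Take the $v_r$ as the columns of $B$, and $\mathcal E=\operatorname{diag}(E_r)$.
\end{proof}

The examples of \cite{E} show that the exceptional set of frequencies in Theorem 2 cannot be replaced by a Diophantine condition independent of $\mathcal H$. Our argument gives no explicit lower bound for $\kappa$. It also does not extend as it stands to $\Z^3$, that is, to three frequencies, since it uses the fact that an energy shell of (1.0) is a strip.

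\end{document}
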